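\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\QB}{\overline{\mathbb{Q}}}
\newcommand{\Line}{\mathbb{P}^1}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\dv}{div}

\title[Belyi maps over function fields]{Belyi Maps over Function Fields and the Grothendieck--Teichm\"uller Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Belyi's theorem in transcendence degree one would imply that the profinite Grothendieck--Teichm\"uller group equals $\gal(\QB/\QQ)$. It would suffice to know that any five points of the projective line over $\overline{\QQ(T)}$ are sent, by some rational function, into a four-element set containing all of its branch points. We do not decide whether this holds in general. We prove that it holds when the five points satisfy a rational linear relation, a monomial relation, or a rational relation of Fermat type.
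\end{abstract}

\maketitle

\section{Introduction}

Write $\br(g)$ for the branch locus of a finite morphism $g$ of curves. Given finite subsets $S$ and $B$ of the projective line over an algebraically closed field of characteristic zero, we say that $S$ \textit{contracts} to $B$ if there is a nonconstant rational function $g$ with $g(S)\cup\br(g)\subseteq B$. The heart of Belyi's theorem \cite{Belyi} is that every finite subset of $\Line(\QB)$ contracts to $\{0,1,\infty\}$. Much is known about the freedom one has in choosing $g$. Mochizuki \cite{Mochizuki} and Scherr and Zieve \cite{SZ} keep a second finite set away from the branch locus, and Buonerba \cite{Buonerba} bounds the ramification indices.

Two basic problems arising from Belyi's theorem remain open. The first concerns its best known consequence, that $\gal(\QB/\QQ)$ acts faithfully on the fundamental group of $\Line\setminus\{0,1,\infty\}$. Drinfeld \cite{Drinfeld} and Ihara \cite{Ihara} showed that this action embeds $\gal(\QB/\QQ)$ in the Grothendieck--Teichm\"uller group $\GT$, which is defined by three explicit equations. It is not known whether the embedding is surjective; see \cite{LS}.

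The second problem is to extend Belyi's theorem to higher dimension. Braungardt \cite{Braungardt} asked whether every variety over $\QB$ is birational to a finite \'etale cover of a moduli space $M_{g,n}$; see also \cite{SV}. The direct approach for surfaces is to apply Belyi's theorem to the generic fiber of a pencil. Let $K$ be an algebraic closure of $\QQ(T)$. What is needed is a positive answer to the following question.

\begin{question}\label{q}
Does every finite subset of $\Line(K)$ contract to a set of four points?
\end{question}

Our main result says that a positive answer, even for sets of five points, would solve the first problem as well.

\begin{thm}\label{main}
If every five-element subset of\/ $\Line(K)$ contracts to a set of four points, then $\GT=\gal(\QB/\QQ)$.
\end{thm}

In fact the five points need not be treated by a single map. We will prove the following stronger statement.

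\begin{thm}\label{directed}
Suppose that
\begin{itemize}
\item[(D)] for all $u,v\in K\setminus\QB$ there exists $t\in K\setminus\QB$ such that both $\{0,1,\infty,u\}$ and $\{0,1,\infty,v\}$ contract to $\{0,1,\infty,t\}$.
\end{itemize}
Then $\GT=\gal(\QB/\QQ)$.
\end{thm}

These results are implications, and they settle neither problem: we have not been able to prove or disprove (D). They show that a statement about rational functions in one variable implies the surjectivity of $\gal(\QB/\QQ)\to\GT$. Equivalently, one non-Galois element of $\GT$ would refute Belyi's theorem over function fields. Toward Question~\ref{q} itself we prove the following unconditional result.

\begin{thm}\label{cases}
Let $u,v\in K\setminus\{0,1\}$, and let $a,b,c,r$ be integers with $(a,b)\ne(0,0)$ and $r\ge1$. Suppose that either
\begin{itemize}
\item $au^r+bv^r=c$, or
\item $u^av^b=1$.
\end{itemize}
Then $\{0,1,\infty,u,v\}$ contracts to a set of four points.
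\end{thm}

The closest earlier work is of two kinds. Pop \cite{Pop} recovered $\gal(\QB/\QQ)$ as the automorphism group of a system of geometric fundamental groups. His system involves arbitrarily small open subsets of $M_{0,5}$, on whose fundamental groups $\GT$ is not known to act. Tsujimura \cite{Tsujimura} and Hoshi, Mochizuki and Tsujimura \cite{HMT} used the cusps of genus-zero Belyi maps to make certain subgroups of $\GT$ act on $\QB$; in \cite{HMT} this is done under group-theoretic hypotheses which include a cofilteredness condition. The construction in Section~\ref{zero} follows their idea. The new features here are that the hypothesis makes no reference to $\GT$ or to fundamental groups, and that the action on $\QB$ is shown to be faithful.

The proof of Theorem~\ref{directed} has three steps. After fixing notation in the next section, we show that each $\sigma\in\GT$ respects the cross-ratio functions arising from families of rational functions with four branch points. Condition (D) puts any two such functions on a common curve. We use this first to attach an automorphism of $\QB$ to $\sigma$. We then use it again, together with a count of zeros and poles, to show that $\sigma$ acts on Belyi maps of every genus through this automorphism. The final section contains the proof of Theorem~\ref{cases}.

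\section{The action on covers}

From here through Section~\ref{any}, varieties are over $\QB$ and fundamental groups are profinite. Put $X=\Line\setminus\{0,1,\infty\}$. Let $X_n=M_{0,n+3}$ be the space of $n$-tuples of distinct points of $X$, and let $\Pi_n=\pi_1(X_n)$. This is the quotient of the profinite pure braid group $\widehat P_{n+2}$ by the full twist. We number the strands so that the $n$ moving points come first, and write $x_{il}$ for the standard generators.

The group $\Pi_1$ is free on $x_{12}$ and $x_{23}$. Let $j\colon\Pi_1\to\Pi_n$ send these to the elements with the same names. Deleting all strands except the first three gives a left inverse of $j$.

An element of $\GT$ is a pair $\sigma=(\lambda,f)$, which acts on $\Pi_1$ by $x_{12}\mapsto x_{12}^\lambda$ and $x_{23}\mapsto f^{-1}x_{23}^\lambda f$. We use the following known facts.
\begin{itemize}
\item[(G1)] The map $\GT\to\out(\Pi_1)$ is injective, and its restriction to $\gal(\QB/\QQ)$ is the natural outer action \cite{Ihara}.
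\item[(G2)] Drinfeld's formulas define actions of $\GT$ on the groups $\widehat P_n$ and $\Pi_n$. They commute with deletion of strands, with the inclusion of $\widehat P_3$ on the first three strands, and with $j$ \cite{Drinfeld,Fresse}. Moreover $\sigma$ sends each $x_{il}$ to a conjugate of its $\lambda$-th power, and it does the same in $\Pi_n$ to the loop of any point around $\infty$ \cite{HS}.
\item[(G3)] For $n\ge2$ we have $\out(\Pi_n)=\GT\times S_{n+3}$, where $S_{n+3}$ permutes the marked points \cite{HMM}.
\end{itemize}

A finite \'etale cover $V$ of $X_n$ corresponds to a finite $\Pi_n$-set. Given $\sigma\in\GT$, let $V'$ be the cover with the same underlying set, on which $\sigma(w)$ acts as $w$ did before. If $V$ is connected then $\pi_1(V')=\sigma(\pi_1(V))$. This operation is functorial and preserves fiber products. By (G2) it commutes with pullback along the maps which forget points. Primes will always refer to this operation, for the element $\sigma$ under discussion.

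Let $H$ be a connected finite \'etale cover of $X$. Its \textit{cusps} are the points of its smooth completion which do not lie in $H$. Each cusp $c$ has a standard inertia generator $\iota_c\in\pi_1(H)$, defined up to conjugacy. Recall that inertia groups are their own normalizers, and that $\iota_c^m$ and $\iota_d^n$ are conjugate for positive integers $m,n$ only if $c=d$ and $m=n$. By (G2) there is a bijection $c\mapsto c'$ from the cusps of $H$ to those of $H'$ such that $\sigma(\iota_c)$ is conjugate to $\iota_{c'}^\lambda$. It commutes with morphisms of covers and preserves ramification indices over $\Line$, so $H$ and $H'$ have the same genus. We extend it linearly to divisors supported on the cusps.

\section{Hurwitz functions}

In this section we fix $\sigma\in\GT$, and we do not assume (D).

Let $t\colon H\to X$ be a connected finite \'etale cover. We call a nonconstant morphism $u\colon H\to X$ a \textit{Hurwitz function} if there is a finite $H$-morphism $g\colon\Line_H\to\Line_H$ which is \'etale over the complement of the sections $0,1,\infty,t$, and which maps the sections $0,1,\infty,u$ into these four sections. This property persists when $H$ is replaced by a connected finite \'etale cover.

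\begin{lemma}\label{spread}
Let $u,t\in K\setminus\QB$, and suppose that $\{0,1,\infty,u\}$ contracts to $\{0,1,\infty,t\}$. Then $u$ is a Hurwitz function on a cover $t\colon H\to X$ with $\QB(H)\subset K$.
\end{lemma}

\begin{proof}
The curve $\Line_K\setminus\{0,1,\infty,t\}$ is the geometric generic fiber of $X_2\to X_1$, and its fundamental group is $\Phi:=\ker(\Pi_2\to\Pi_1)$. Thus the contracting map corresponds to an open subgroup $\Delta$ of $\Phi$. Choose an open normal subgroup $N$ of $\Pi_2$ with $N\cap\Phi\subseteq\Delta$, so that $\Delta N\cap\Phi=\Delta$. Let $Y\to X_2$ correspond to $\Delta N$, and let $H\to X$ correspond to the image of $\Delta N$ in $\Pi_1$. The geometric generic fiber of $Y\to H$ is the given cover.

By Abhyankar's lemma, the normalization of $\Line_H$ in $Y$ is smooth over $H$, and the reduced complement of $Y$ in it is finite \'etale over $H$. After passing to a finite \'etale cover of $H$, the points $0,1,\infty,u$ therefore extend to disjoint sections. The first three identify the normalization with $\Line_H$.
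\end{proof}

Let $u$ be a Hurwitz function, and let $Y\subset\Line_H$ be the complement of $g^{-1}(\{0,1,\infty,t\})$. This is a connected finite \'etale cover of $X_2$. The fibers of $Y'\to H'$ are connected and have the same degree and ramification indices as those of $Y\to H$, so they have genus zero.

The punctures of a fiber of $Y\to H$ correspond to conjugacy classes of inertia groups in $\pi_1(Y)\cap\Phi$. A puncture extends to a section precisely when $\pi_1(Y)$ preserves its class. Hence the sections $0,1,\infty,u$ determine four disjoint sections of the completion of $Y'$ over $H'$. We put the first three at $0,1,\infty$, and call the fourth $u'\colon H'\to X$.

The next result is a form of the ``synchronization of tripods'' of Hoshi and Mochizuki \cite{HM}. For a constant map $g$, compare \cite{Tsujimura}.

\begin{prop}\label{equivariant}
For a suitable choice of paths between base points, we have $u'_*\circ\sigma=\sigma\circ u_*$ as homomorphisms $\pi_1(H)\to\Pi_1$.
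\end{prop}

\begin{proof}
Write points of $X_4$ as $(y_1,y_2,y_3,t)$, and let $p_i\colon\Pi_4\to\Pi_2$ be induced by projection to $(y_i,t)$. Put
\[
V=\{(z_1,z_2,z_3)\in Y\times_HY\times_HY\colon\ g(z_1),g(z_2),g(z_3)\text{ are distinct}\}.
\]
This is a finite \'etale cover of $X_4$. It is also a dense open subset of $H\times X_3$, so it is connected. Take the base points $y_1,y_2,y_3$ in a small disc. Then $V$ corresponds to the set of triples of sheets of $Y$ lying over a common sheet of $H$, with $\Pi_4$ acting on the $i$-th entry through $p_i$. By (G2), the same construction applied to $Y'$ yields $V'$. We base both covers at a triple $\omega$ whose entries are equal.

Consider the surjection
\[
q\colon\pi_1(V)\to\pi_1(H)\times\Pi_3
\]
and its analogue $q'$ for $V'$. The kernel of $q$ is topologically generated by the inertia groups of the components of $(H\times X_3)\setminus V$. These components are of two types:
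\begin{enumerate}
\item $z_i$ lies in a component of $\Line_H\setminus Y$ other than $0,1,\infty$;
\item a component of $g(z_i)=g(z_l)$ other than $z_i=z_l$.
\end{enumerate}
We claim that $\sigma$ preserves each type. An inertia group lying over a divisor $y_i\in\{0,1,\infty,t\}$ is mapped by $p_i$ to an inertia group in $\pi_1(Y)$, and the latter determines the relevant component of $\Line_H\setminus Y$. Since $\sigma$ commutes with $p_i$, this proves the claim for type (1).

The inertia groups over $y_i=y_l$ are generated by the elements $w^{-1}x_{il}w$ with $w\in\Pi_4$, and those of type (2) arise when the $i$-th and $l$-th entries of $w\omega$ differ. By (G2) we have $\sigma(x_{il})=b^{-1}x_{il}^\lambda b$, where $b$ is a profinite pure braid on the first three strands. Each of $p_1,p_2,p_3$ kills $b$. So $b\sigma(w)$ moves $\omega$ in $V'$ exactly as $w$ moves it in $V$, which proves the claim for type (2).

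Thus $\sigma$ induces an isomorphism $\pi_1(H)\times\Pi_3\to\pi_1(H')\times\Pi_3$ lying over $\sigma\colon\pi_1(H)\to\pi_1(H')$. It preserves $\Pi_3$, and hence also the centralizer of $\Pi_3$. The group $\Pi_3$ has trivial center, being an iterated extension of nonabelian free profinite groups. So our isomorphism has the form $\sigma\times\rho$ with $\rho$ an automorphism of $\Pi_3$.

The preceding description of inertia groups also shows that $\rho$ preserves the conjugacy class of inertia groups of each divisor $z_i=z_l$, $z_i=0$, $z_i=1$ and $z_i=\infty$. Different pairs of marked points give different classes, as one sees in the abelianization, and no nontrivial permutation of the six marked points preserves all twelve of these pairs. By (G3), $\rho$ agrees with some $\rho_0\in\GT$ up to an inner automorphism.

Next we show that $\rho_0=\sigma$. The subgroup $j(\Pi_1)$ of $\Pi_4$ is killed by every $p_i$, so it lies in both $\pi_1(V)$ and $\pi_1(V')$. The three entries of $\omega$ lie in one disc which $g$ maps biholomorphically to our small disc. Moving that disc to standard position, we obtain $q\circ j=(1,j)$, and likewise $q'\circ j=(1,j)$. Since $\sigma$ commutes with $j$, it follows that $\rho\circ j=j\circ\sigma$. On the other hand, $\rho\circ j$ is conjugate to $\rho_0\circ j=j\circ\rho_0$. Applying the left inverse of $j$, we find that $\rho_0$ and $\sigma$ agree in $\out(\Pi_1)$. By (G1) they are equal.

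Now forget $z_2$ and $z_3$, and let $z\colon Y\to X$ and $z'\colon Y'\to X$ be the fiber coordinates. Since $\pi_1(V)$ surjects onto $\pi_1(Y)$, we have shown that $z'_*\circ\sigma$ is conjugate to $\sigma\circ z_*$ on $\pi_1(Y)$. Let $I\subset\pi_1(Y)$ be an inertia group of the section $u$. The corresponding decomposition group normalizes $I$ and surjects onto $\pi_1(H)$. As $I$ is its own normalizer in $\pi_1(Y)\cap\Phi$, the decomposition group is the full normalizer of $I$ in $\pi_1(Y)$. Hence $\sigma$ carries it to a decomposition group of the section $u'$. On these two groups, $z_*$ and $z'_*$ factor through $u_*$ and $u'_*$, and the result follows.
\end{proof}

We will mostly use the following numerical consequence.

\begin{lemma}\label{mult}
Let $E\to X$ be a connected finite \'etale cover, and let $h\colon H\to E$ be a morphism whose composition with $E\to X$ is a Hurwitz function $u$. Then $u'$ lifts to a nonconstant morphism $h'\colon H'\to E'$ such that
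\[
h'^*(P')=(h^*P)'
\]
for every cusp $P$ of $E$. In particular $\deg(h')=\deg(h)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{equivariant}, $u'_*$ maps $\pi_1(H')$ into $\sigma(\pi_1(E))=\pi_1(E')$. This gives a lift $h'$ with $h'_*\circ\sigma=\sigma\circ h_*$. A cusp $c$ of $H$ occurs in $h^*P$ with multiplicity $m>0$ if and only if $h_*(\iota_c)$ is conjugate to $\iota_P^m$. Since $\lambda$ is invertible in $\widehat{\mathbb Z}$, this holds if and only if $h'_*(\iota_{c'})$ is conjugate to $\iota_{P'}^m$. Only cusps can map to cusps, so this proves the formula.
\end{proof}

\section{Genus zero}\label{zero}

We now assume (D). By Lemma~\ref{spread}, any two elements of $K\setminus\QB$ are then Hurwitz functions on a common cover $H$ with $\QB(H)\subset K$.

Call a nonconstant $\beta\in\QB(x)$ \textit{normalized} if both $\br(\beta)$ and $\beta(\{0,1,\infty\})$ are contained in $\{0,1,\infty\}$. Then $U_\beta:=\beta^{-1}(X)$ is an open subset of $X$, which we regard as a cover of $X$ by means of $\beta$. By Belyi's theorem, any finite subset of $\Line(\QB)$ consists of cusps of some $U_\beta$.

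Fix $\sigma\in\GT$. The curve $U'_\beta$ has genus zero, so it has a unique coordinate $x'$ taking the values $0,1,\infty$ at the cusps $0',1',\infty'$. For each cusp $a$ of $U_\beta$, put $\tau_\beta(a):=x'(a')$.

\begin{prop}\label{field}
There exists $\tau\in\gal(\QB/\QQ)$ such that $\tau_\beta(a)=\tau(a)$ for every normalized $\beta$ and every cusp $a$ of $U_\beta$.
\end{prop}

\begin{proof}
We first show that $\tau_\beta(a)=\tau_\gamma(a)$ whenever $a$ is a cusp of both $U_\beta$ and $U_\gamma$. Pick $z\in K\setminus\QB$, and choose $H$ on which $\beta(z)$ and $\gamma(z)$ are Hurwitz functions. After replacing $H$ by a component of the pullback of $U_\beta\to X$ along $\beta(z)$, we may assume that $z\in\QB(H)$. Then $z$ defines morphisms $H\to U_\beta$ and $H\to U_\gamma$. Apply Lemma~\ref{mult} to each of them, and compose with the coordinates on $U'_\beta$ and $U'_\gamma$. This yields two functions $z_1,z_2$ on $H'$ satisfying
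\[
z_1^*(b)=(z^*b)'=z_2^*(b)\qquad\text{for }b\in\{0,1,\infty\}.
\]
Therefore $z_1=z_2$. If $c$ is a cusp of $H$ with $z(c)=a$, then
\[
\tau_\beta(a)=z_1(c')=z_2(c')=\tau_\gamma(a).
\]

Thus the maps $\tau_\beta$ combine to give an injection $\tau\colon\QB\to\QB$ which fixes $0$ and $1$. Let $a,b,w\in\QB$ with $a\ne b$, and choose $\beta$ for which these points are cusps. The function $\gamma(x):=\beta(a+(b-a)x)$ is normalized, and it defines the same cover as $\beta$ in a different coordinate. The coordinate on $U'_\gamma$ is accordingly $(x'-\tau(a))/(\tau(b)-\tau(a))$, whence
\[
\tau\Bigl(\frac{w-a}{b-a}\Bigr)=\frac{\tau(w)-\tau(a)}{\tau(b)-\tau(a)}.
\]
Taking $a=0$ shows that $\tau$ is multiplicative, and taking $(a,b)=(1,0)$ shows that $\tau(1-w)=1-\tau(w)$. Hence $\tau$ is a field endomorphism of $\QB$, and so it is an automorphism.
\end{proof}

\section{Arbitrary genus}\label{any}

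It remains to show that $\sigma$ is determined by $\tau$. The idea is that a plane model of a Belyi map is determined by finitely many of its points, and we can arrange that the coordinates of these points are cusps.

\begin{prop}\label{faithful}
Assume \textup{(D)}, and let $\sigma\in\GT$ be such that $\tau_\beta(a)=a$ for all $\beta$ and $a$. Then $D'\cong D$ for every connected finite \'etale cover $D$ of $X$.
\end{prop}

\begin{proof}
Let $\varphi\colon C\to\Line$ be the completion of $D\to X$, and choose a nonconstant $w$ with $\QB(C)=\QB(\varphi,w)$. Put $n=\deg(\varphi)$ and $m=\deg(w)$. The irreducible polynomial $F\in\QB[x,y]$ with $F(\varphi,w)=0$ has degree $m$ in $x$ and degree $n$ in $y$. Let $S\subset C(\QB)$ consist of $2mn+1$ points at which $\varphi$ and $w$ are finite. Choose a normalized $\beta$ such that the cusps of $U_\beta$ include
\[
\varphi(S)\ \cup\ w(S)\ \cup\ \varphi\bigl(w^{-1}(\{0,1,\infty\})\bigr).
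\]
Put $E=\varphi^{-1}(U_\beta)$, which is a finite \'etale cover of $X$ by means of $\beta\circ\varphi$. The points of $S$ and of $w^{-1}(\{0,1,\infty\})$ are cusps of $E$. The morphism of covers $E\to U_\beta$ gives a morphism $E'\to U'_\beta$. Composing it with $x'$ yields a function $\psi$ on $E'$ of degree $n$, and our hypothesis says that $\psi(P')=\varphi(P)$ for every cusp $P$ of $E$.

We first check that $\psi$ is the Belyi map of $D'$. The inclusion $x\colon U_\beta\to X$ is a Hurwitz function, as one sees by taking $H=U_\beta$ and $g=\beta$. By Lemma~\ref{mult}, the associated function on $U'_\beta$ has degree one and takes the values $0,1,\infty$ at $0',1',\infty'$, so it is the coordinate $x'$. Since $E$ is the pullback of $D$ along $x$, Proposition~\ref{equivariant} shows that $E'$ is the pullback of $D'$ along $x'$. This proves the assertion. It now suffices to find an isomorphism $\QB(C)\to\QB(E')$ over $\QB$ which sends $\varphi$ to $\psi$.

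Embed $\QB(C)$ in $K$, and choose $H$ on which $\beta(\varphi)$ and $\beta(w)$ are Hurwitz functions. After replacing $H$ by a component of the pullback of $E\to X$ along $\beta(\varphi)$, we may assume that $\QB(C)\subseteq\QB(H)$. This gives a morphism $h\colon H\to E$, say of degree $e$, and $w\circ h$ maps $H$ into $U_\beta$. Apply Lemma~\ref{mult} to $h$ and to $w\circ h$. We obtain a morphism $h'\colon H'\to E'$ of degree $e$, and a function $W$ on $H'$ of degree $me$ such that
\begin{equation}\label{W}
W^*(a)=\bigl((w\circ h)^*a\bigr)'\qquad\text{for every cusp $a$ of $U_\beta$.}
\end{equation}
We use $h'$ to view $\QB(E')$ as a subfield of $\QB(H')$.

We claim that $F(\psi,W)=0$. Let $P\in S$, and let $c$ occur in $h^*P$ with multiplicity $e_c$. Then $c'$ occurs in $h'^*(P')$ with the same multiplicity, so $\psi-\varphi(P)$ vanishes at $c'$ to order at least $e_c$. By \eqref{W}, so does $W-w(P)$. Since $F(\varphi(P),w(P))=0$, the same is true of $F(\psi,W)$. Summing over $c$ and $P$, we find that $F(\psi,W)$ has at least $(2mn+1)e$ zeros on the completion of $H'$, counted with multiplicity. Its polar divisor has degree at most
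\[
m\cdot ne+n\cdot me=2mne.
\]
This proves the claim.

Next we show that $W\in\QB(E')$. The divisor of $w$ is supported on the cusps of $E$, so \eqref{W} and Lemma~\ref{mult} give
\[
\dv(W)=\bigl(h^*\dv(w)\bigr)'=h'^*\bigl(\dv(w)'\bigr).
\]
Hence $W^e$ has the same divisor as the norm of $W$ to $\QB(E')$, so that $W^e\in\QB(E')$. In the same way $(W-1)^e\in\QB(E')$. Any conjugate $W_1$ of $W$ over $\QB(E')$ therefore satisfies $W_1=\zeta W$ and $W_1-1=\xi(W-1)$ for some roots of unity $\zeta$ and $\xi$. As $W$ is nonconstant, this forces $\zeta=\xi=1$. Thus $W\in\QB(E')$.

Since $F$ is irreducible, $\QB(\psi,W)$ has degree $n$ over $\QB(\psi)$, and so it equals $\QB(E')$. The required isomorphism is given by $\varphi\mapsto\psi$ and $w\mapsto W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{directed}]
Let $\sigma\in\GT$, and let $\tau$ be as in Proposition~\ref{field}. By (G1), $\tau$ acts on covers and their cusps by Galois conjugation. Hence $\tau^{-1}\sigma$ satisfies the hypothesis of Proposition~\ref{faithful}. It follows that $\tau^{-1}\sigma$ preserves every open normal subgroup of $\Pi_1$, and thus every closed normal subgroup. Jarden \cite{Jarden} proved that any automorphism of a nonabelian free profinite group with this property is inner. Now (G1) gives $\sigma=\tau$.
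\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We verify (D). Let $u,v\in K\setminus\QB$. If $u=v$ then we may take $t=u$. Otherwise $\{0,1,\infty,u,v\}$ contracts to a set of four points, which a fractional linear transformation moves to $\{0,1,\infty,t\}$. If $t$ were in $\QB$ then the contracting cover would descend to $\QB$, together with the points above these four points. The cross-ratio of $0,1,\infty,u$ would then be algebraic, which is false. So $t\notin\QB$, and Theorem~\ref{directed} applies.
\end{proof}

\section{Contracting by means of a relation}

We end by showing that one linear or monomial relation among finitely many points allows us to remove one point. The rational functions we use are those of Belyi's second proof \cite{Belyi2}, which also appear in \cite[\S3]{SZ}.

\begin{prop}\label{relation}
Let $s_1,\dots,s_m$ be distinct elements of an algebraically closed field of characteristic zero. Let $n_1,\dots,n_m$ be integers, not all zero, whose sum is zero.
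\begin{itemize}
\item If $\sum n_is_i=0$, then $\{\infty,s_1,\dots,s_m\}$ contracts to a set of $m$ points.
\item If the $s_i$ are nonzero and $\prod s_i^{n_i}=1$, then $\{0,\infty,s_1,\dots,s_m\}$ contracts to a set of $m+1$ points.
\end{itemize}
\end{prop}

\begin{proof}
Renumber so that the nonzero exponents are $n_1,\dots,n_l$, and put
\[
g(x)=\prod_{i=1}^l(x-s_i)^{n_i}.
\]
Then $g(\infty)=1$, and $g$ maps $s_1,\dots,s_l$ into $\{0,\infty\}$. Every other critical point of $g$ is a root of the nonzero polynomial $Q$ defined by
\[
\sum_{i=1}^l\frac{n_i}{x-s_i}=\frac{Q(x)}{\prod_{i=1}^l(x-s_i)}.
\]
Thus $\br(g)\cup g(\{\infty,s_1,\dots,s_m\})$ has at most $3+\deg(Q)+(m-l)$ elements. At infinity the left side above is $(\sum n_is_i)x^{-2}+O(x^{-3})$. In the first case this gives $\deg(Q)\le l-3$, as required. In the second case it gives $\deg(Q)\le l-2$, and $g(0)=1$ contributes no further point.
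\end{proof}

\begin{proof}[Proof of Theorem~\ref{cases}]
We may assume that $u\ne v$. If $u^av^b=1$, apply the second part of Proposition~\ref{relation} to the points $u,v,1$ with exponents $a,b,-a-b$.

Now suppose that $au^r+bv^r=c$. The map $x^r$ contracts $\{0,1,\infty,u,v\}$ to $\{0,1,\infty,u^r,v^r\}$. If this set has fewer than five elements then we are done. Otherwise apply the first part of Proposition~\ref{relation} to the points $u^r,v^r,1,0$ with exponents $a,b,-c,c-a-b$, and compose the two maps.
\end{proof}

\begin{remark}
Any polynomial relation over $\QQ$ between $u$ and $v$ can be broken into linear and monomial relations by adjoining auxiliary points. This does not answer Question~\ref{q}, since the map which exploits one of these relations will in general destroy the others. Theorem~\ref{main} shows that any way around this difficulty would prove that $\GT=\gal(\QB/\QQ)$.
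\end{remark}

\begin{thebibliography}{99}

\bibitem{Belyi} G. V. Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Math. USSR Izv. \textbf{14} (1980), 247--256.

\bibitem{Belyi2} G. V. Belyi, \emph{A new proof of the three point theorem}, Sb. Math. \textbf{193} (2002), 329--332.

\bibitem{Braungardt} V. Braungardt, \emph{Covers of moduli surfaces}, Compos. Math. \textbf{140} (2004).

\bibitem{Buonerba} F. Buonerba, \emph{Belyi maps with bounded ramification and universal curves}, arXiv:2612.27302.

\bibitem{Drinfeld} V. G. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\gal(\QB/\QQ)$}, Leningrad Math. J. \textbf{2} (1991), 829--860.

\bibitem{Fresse} B. Fresse, \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups, Part 1}, Math. Surveys Monogr. \textbf{217}, Amer. Math. Soc., 2017.

\bibitem{HS} D. Harbater and L. Schneps, \emph{Fundamental groups of moduli and the Grothendieck--Teichm\"uller group}, Trans. Amer. Math. Soc. \textbf{352} (2000).

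\bibitem{HMM} Y. Hoshi, A. Minamide and S. Mochizuki, \emph{Group-theoreticity of numerical invariants and distinguished subgroups of configuration space groups}, Kodai Math. J. \textbf{45} (2022).

\bibitem{HM} Y. Hoshi and S. Mochizuki, \emph{Topics surrounding the combinatorial anabelian geometry of hyperbolic curves II}, Lecture Notes in Math. \textbf{2299}, Springer, 2022.

\bibitem{HMT} Y. Hoshi, S. Mochizuki and S. Tsujimura, \emph{Combinatorial construction of the absolute Galois group of the field of rational numbers}, RIMS preprint, 2020.

\bibitem{Ihara} Y. Ihara, \emph{On the embedding of $\gal(\QB/\QQ)$ into $\GT$}, in: The Grothendieck theory of dessins d'enfants, Cambridge Univ. Press, 1994.

\bibitem{Jarden} M. Jarden, \emph{Normal automorphisms of free profinite groups}, J. Algebra \textbf{62} (1980).

\bibitem{LS} P. Lochak and L. Schneps, \emph{Open problems in Grothendieck--Teichm\"uller theory}, in: Problems on mapping class groups and related topics, Amer. Math. Soc., 2006.

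\bibitem{Mochizuki} S. Mochizuki, \emph{Noncritical Belyi maps}, Math. J. Okayama Univ. \textbf{46} (2004).

\bibitem{Pop} F. Pop, \emph{Finite tripod variants of I/OM: on Ihara's question/Oda--Matsumoto conjecture}, Invent. Math. \textbf{216} (2019).

\bibitem{SZ} Z. Scherr and M. E. Zieve, \emph{Separated Belyi maps}, arXiv:1310.2555.

\bibitem{SV} J. Sijsling and J. Voight, \emph{On computing Belyi maps}, arXiv:1311.2529.

\bibitem{Tsujimura} S. Tsujimura, \emph{Combinatorial Belyi cuspidalization and arithmetic subquotients of the Grothendieck--Teichm\"uller group}, Publ. Res. Inst. Math. Sci. \textbf{56} (2020).

\end{thebibliography}

\end{document}
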